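\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lra}{\longrightarrow}
\newcommand{\e}{\mathrm{e}}
\newcommand{\td}{\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\hS}{\widehat{\Sigma}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}\ }
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Div}{div}

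\title{Spatially closed spacetimes with the null energy condition:\\ A topological splitting theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a Lorentzian counterpart of the theorems of Bochner and Cheeger--Gromoll on compact manifolds, assuming only the null energy condition and null geodesic completeness.
The first Betti number $k$ of a compact $n$-dimensional Cauchy hypersurface is then at most $n$, with equality only for static flat tori.
If $k \ge 2$, the universal cover is a warped product with fiber the Minkowski space $\R^{1,k}$.
In four dimensions this determines all possible spatial topologies: either the Cauchy hypersurface is finitely covered by $S^3$ or $S^2 \times S^1$, or the spacetime is a flat product.
No expansion, trapped surface, symmetry or genericity condition is imposed.
\end{abstract}

\section{Introduction}

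This paper determines which closed $3$-manifolds can be the Cauchy hypersurface of a null geodesically complete spacetime satisfying the \emph{null energy condition}, that is, $\Ric(v,v) \ge 0$ for all null vectors $v$.
For a universe which at some moment expands in all directions, there is the following theorem of Galloway and Ling \cite{GL1}.

\begin{theorem}[Cosmological singularity theorem]\label{th:GL}
Let $(M,g)$ be a $4$-dimensional spacetime satisfying the null energy condition, and let $\Sigma$ be a compact spacelike Cauchy hypersurface with positive definite second fundamental form.
Then $\Sigma$ is covered by $S^3$, or $(M,g)$ is past null geodesically incomplete.
\end{theorem}

The null energy condition is insensitive to a cosmological constant and holds for the scalar fields of inflation.
In this it differs from the strong energy condition, which appears in Hawking's theorem and in Bartnik's splitting conjecture \cite{Ba}.
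It is therefore of interest to know whether topology alone forces incompleteness under this weaker condition.

Earlier results in this direction have additional hypotheses.
Andersson and Galloway \cite{AG} assume de Sitter asymptotics.
Ling, Rossdeutscher, Simon and Steinbauer \cite{LRSS} weaken the convexity in Theorem~\ref{th:GL} to $2$-convexity, and surface bundles over the circle then appear as a further alternative.
Galloway and Ling \cite{GL2} obtain a foliation by totally geodesic null hypersurfaces from a nonseparating marginally outer trapped surface.
In dimension $2+1$, Galloway, Ling and Ohanyan \cite{GLO} prove flatness when such a foliation is given and the dominant energy condition holds.
Spatially homogeneous models of Bianchi type I are treated in \cite{GHS,ZZ}.
On the other hand, M\"uller \cite{Mu} showed that the null energy condition together with completeness in \emph{one} time direction puts no restriction on the topology.

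We show that completeness in both directions needs no additional hypothesis.

\begin{theorem}[Splitting theorem]\label{th:main}
Let $(M,g)$ be a null geodesically complete spacetime of dimension $n+1 \ge 3$ which satisfies the null energy condition and has a compact Cauchy hypersurface $\Sigma$.
Put $k:=b_1(\Sigma)$.
\begin{enumerate}[{\rm (i)}]
\item Every primitive class $\alpha \in H^1(M;\Z)$ is represented by a smooth submersion $U_\alpha:M \lra \R/\Z$ whose fibers are connected, totally geodesic null hypersurfaces.
If $k \ge 1$, then a finite cover of $\Sigma$ is diffeomorphic to a product $Q \times S^1$.
\item We have $k \le n$.
If $k \ge 2$, then the universal cover of $(M,g)$ is isometric to a warped product
\[ \big( Y \times \R^{1,k},\ h+N^2 g_0 \big), \]
where $(Y,h)$ is a complete Riemannian manifold, $N$ is a positive function on $Y$, and $g_0$ is the Minkowski metric.
\item If $k=n$, then $(M,g)$ is isometric to $(\R \times T^n,-\td t^2+h)$ with $h$ flat.
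\end{enumerate}
\end{theorem}

Here $b_1$ is the first Betti number, and a class is \emph{primitive} if it maps $\pi_1(M)$ onto $\Z$.
For products $-\td t^2+h$ the null energy condition means $\Ric_h \ge 0$.
The theorem thus extends Bochner's estimate of $b_1$, and the corresponding splitting of Cheeger and Gromoll \cite{CG}, to arbitrary time-dependent metrics.
Neither the warping function nor the restriction $k \ge 2$ can be removed (Remark~\ref{rm:sharp}).
Together with the work of Perelman and Agol on $3$-manifolds, the theorem answers the question posed at the beginning.

\begin{corollary}[Singularities from topology]\label{cr:main}
Let $(M,g)$ be a $4$-dimensional spacetime which satisfies the null energy condition and has a compact Cauchy hypersurface $\Sigma$.
Then at least one of the following holds:
\begin{enumerate}[$(1)$]
\item $(M,g)$ is null geodesically incomplete;
\item $\Sigma$ is finitely covered by $S^3$ or $S^2 \times S^1$;
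\item $(M,g)$ is isometric to $(\R \times \Sigma,-\td t^2+h)$ with $h$ flat.
\end{enumerate}
The same is true in dimension $2+1$, with $(2)$ replaced by ``$\Sigma$ is covered by $S^2$''.
\end{corollary}

Every manifold in (2) or (3) carries a metric of nonnegative Ricci curvature, and hence occurs in a complete product spacetime satisfying the null energy condition.
So the list of topologies is exact.

The strategy is the one used for timelike lines by Lu, Minguzzi and Ohta \cite{LMO}, after Eschenburg \cite{Es}.
There, one line is extended to a congruence of lines by means of future and past Busemann functions, passing to a covering when necessary.
The lack of ellipticity is overcome by minimizing a perturbed function on a spacelike hypersurface and comparing with smooth supports.
We carry this out for null lines in an infinite cyclic cover, with certain future and past sets, called horoballs below, in place of the sublevel sets of Busemann functions.
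Galloway's null splitting theorem \cite{Ga} puts every null line in a totally geodesic hypersurface.
The main difficulty is to find such a hypersurface with compact cross-sections, because the boundary of a horoball might wind infinitely often along an observer horizon.
We exclude this by a barrier built from a periodic cell problem on the horizon.
The drift of that problem has no definite sign, and the barrier works against one of the two directions of winding, which is enough.

The plan of the paper is the following.
Section~\ref{sc:pre} fixes the notation, and Section~\ref{sc:horo} develops horoballs and null lines.
The barrier argument occupies Section~\ref{sc:key}.
We construct the foliations in Section~\ref{sc:fol}, and deduce Theorem~\ref{th:main} and Corollary~\ref{cr:main} in Section~\ref{sc:split}.

\section{Preliminaries for spatially closed spacetimes}\label{sc:pre}

Our references for Lorentzian geometry are \cite{BEE,ON}.
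Spacetimes are smooth, connected and time oriented, of signature $(-,+,\ldots,+)$.
From now on $(M,g)$ satisfies the hypotheses of Theorem~\ref{th:main}.
They are invariant under time reversal, so each statement below has a time dual.

By \cite{BS} we may write $M=\R \times \Sigma$, where $\del_t$ is future timelike and the slices $\{t\} \times \Sigma$ are smooth spacelike Cauchy hypersurfaces.
A connected covering $\Sigma'$ of $\Sigma$ gives a spacetime $M'=\R \times \Sigma'$ with the same properties, except possibly compactness of the slices.
We write $\Sigma'_t:=\{t\} \times \Sigma'$, identify $\Sigma'$ with $\Sigma'_0$, and put
\[ A_t:=A \cap \Sigma'_t \qquad \text{for } A \subset M'. \]
Distances in $\Sigma'$ refer to the metric induced on $\Sigma'_0$.

Since $\Sigma$ is compact, causal curves have \emph{finite speed}: the projection to $\Sigma'$ of a causal curve in $\{|t| \le T\}$ has length bounded in terms of $T$.
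Hence $J^{\pm}(A)$ is closed if $A$ is a closed subset of a slice.
If $A \subset \Sigma'_{-T}$ is connected and $T>0$, then $J^+(A)_0$ is connected, because it is the projection of $J^+(A) \cap \{t \le 0\}$ along $\del_t$.

Let $\bn$ be the future unit normal of $\Sigma'$.
The \emph{null expansion} of a hypersurface $S \subset \Sigma'$ with unit normal $\nu$ is $\theta(S):=\Div_S(\bn+\nu)$.
We call $S$ \emph{marginal} if $\theta(S) \equiv 0$.
For a $C^2$-function $f$ with $\td f \neq 0$, we write $\theta[f]$ for the null expansion of its level sets, with $\nu$ pointing towards larger $f$.

Let $Q \subset \Sigma'$ be a compact connected hypersurface with unit normal $\nu$.
A \emph{collar} of $Q$ is a neighborhood with coordinates $(y,\rho) \in Q \times (-\delta_0,\delta_0)$ such that $Q=\{\rho=0\}$ and $\td\rho(\nu)>0$.
Let $D$ be the Levi-Civita connection of $Q$.
The null expansion of a graph $\rho=w(y)$ has the quasilinear form
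\begin{equation}\label{eq:graph}
\theta(w)=-a^{ij}(y,w,\td w)D_{ij}w+b(y,w,\td w),
\end{equation}
where $a^{ij}(y,\rho,p)$ and $b(y,\rho,p)$ are smooth, $(a^{ij})$ is positive definite, and $b(y,\rho,0)=\theta[\rho]$.
For functions $\zeta$ of $y$ we set
\begin{equation}\label{eq:L}
\begin{split}
\cL_\rho \zeta &:=a^{ij}(y,\rho,0)D_{ij}\zeta-\frac{\del b}{\del p_i}(y,\rho,0)D_i\zeta, \\
|\td\zeta|_\rho^2 &:=a^{ij}(y,\rho,0)D_i\zeta D_j\zeta.
\end{split}
\end{equation}

The following construction is standard (cf.\ \cite[Lemma~1]{GL2}).

\begin{lemma}[Adapted collars]\label{lm:collar}
Let $Q$ be compact, connected and marginal.
\begin{enumerate}[{\rm (i)}]
\item If $\min \theta(w) \le 0$ for all small smooth $w>0$, then $Q$ has a collar in which $\theta[\rho] \le 0$ for $\rho \ge 0$.
\item If $\min \theta(w) \le 0 \le \max \theta(w)$ for all small smooth $w$, then $Q$ has a collar in which $\theta[\rho] \equiv 0$.
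\end{enumerate}
\end{lemma}

\begin{proof}
The linearization $L$ of \eqref{eq:graph} at $w=0$ has a real simple eigenvalue $\lambda$ for which both $L$ and its adjoint have a positive eigenfunction (see \cite{AMS}).
Let $L\phi=\lambda\phi$ with $\phi>0$, so that $\theta(\ve\phi)=\ve\lambda\phi+O(\ve^2)$.
Then $\lambda \le 0$ in (i) and $\lambda=0$ in (ii).
If $\lambda<0$, we take the graphs of $\rho\phi$ as the level sets of the new collar.

If $\lambda=0$, then $(w,\kappa) \longmapsto (Lw-\kappa,\int_Q w)$ is an isomorphism from $C^{2,1/2}(Q) \times \R$ to $C^{0,1/2}(Q) \times \R$.
The inverse function theorem and elliptic regularity give a smooth family $w_\rho$ with $w_0=0$, $\int_Q w_\rho=\rho$ and $\theta(w_\rho)=\kappa(\rho)$ constant on $Q$.
Its derivative at $\rho=0$ is a positive multiple of $\phi$, so the graphs form a collar.
The hypothesis gives $\kappa(\rho) \le 0$ for $\rho \ge 0$ in (i), and $\kappa \equiv 0$ in (ii).
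\end{proof}

\section{Horoballs and null lines}\label{sc:horo}

\subsection{Horoballs}

\begin{definition}[Horoballs]
A \emph{future horoball} is a nonempty closed set $F \subset M'$ such that $J^+(F) \subset F$ and every point of $F$ is the endpoint of a past inextendible causal curve contained in $F$.
\emph{Past horoballs} are defined dually.
\end{definition}

These are the closures of unions of terminal indecomposable future sets, respectively past sets, in the sense of \cite{GKP}.
The union of two future horoballs is a future horoball.
A future horoball $F$ meets every slice, $\Int F=I^+(F)$, and $\del F$ is a closed achronal topological hypersurface, possibly empty.
A causal curve in $F$ which ends on $\del F$ lies in $\del F$.
Thus each point of $\del F$ is the endpoint of an achronal past inextendible null geodesic in $\del F$, which we call a \emph{ray}.

Limits of closed sets are understood in the sense of Kuratowski, so every sequence has a convergent subsequence.
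The next lemma is a variant of the achronal limits of \cite{GV}.

\begin{lemma}[Limits]\label{lm:limit}
Let $F^j$ be future horoballs, or let $F^j=J^+(A^j)$ for closed sets $A^j \subset \Sigma'_{-j}$.
If all $F^j_0$ meet a fixed compact set, then a subsequence converges to a future horoball $F$, and $F^j_0 \to F_0$ along it.
\end{lemma}

\begin{proof}
Let $F \neq \emptyset$ be a subsequential limit.
As the relation $\ll$ is open, $I^+(F) \subset F$, and hence $J^+(F) \subset F$.
If $x_j \in F^j$ tend to $x$, then causal curves in $F^j$ from $\Sigma'_{-j}$ to $x_j$, parametrized by $t$, subconverge to a past inextendible causal curve in $F$ ending at $x$.
Finally, any $x \in F_0$ is a limit of points of $F \cap \{t<0\}$.
Approximating these by points of $F^j$ and moving up to $\Sigma'$ along $\del_t$, we obtain $x \in \lim F^j_0$.
\end{proof}

The following lemma plays the role of the Laplacian comparison theorem.

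\begin{lemma}[Comparison]\label{lm:comp}
Let $f$ be a $C^2$-function near $x \in \Sigma'$ with $\td f(x) \neq 0$.
If $P$ is a past horoball and $f|_{P_0}$ has a local minimum at $x \in P_0$, then $\theta[f](x) \ge 0$.
If $F$ is a future horoball and $f|_{F_0}$ has a local maximum at $x \in F_0$, then $\theta[f](x) \le 0$.
\end{lemma}

\begin{proof}
We prove the first assertion.
Since $x \in \del P$, there is a ray $\eta:[0,\infty) \lra \del P$ from $x$, with $\dot{\eta}(0)=\bn+\nu$ for a unit vector $\nu \in T_x\Sigma'$.
It is achronal, so no point $\eta(s)$ is conjugate to $x$.
The past null cone of $\eta(s)$ therefore has a smooth sheet $C$ through $x$, and the Raychaudhuri equation gives $\theta(C_0)(x) \ge -(n-1)/s$.
Near $x$, the side of $C_0$ into which $\nu$ points lies in $P$, and so in $\{f \ge f(x)\}$.
Hence $\nu=\nabla f/|\nabla f|$ at $x$ and $\theta[f](x) \ge \theta(C_0)(x)$.
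Now let $s \to \infty$.
\end{proof}

We shall use Penrose's argument in the following form.

\begin{lemma}[Touching horoballs]\label{lm:touch}
Let a compact connected hypersurface $S$ divide $\Sigma'$ into closed sides $D^-$ and $D^+$, with $\nu$ pointing into $D^+$.
Suppose that $D^-$ is unbounded, or that some future horoball is disjoint from $D^+$.
Then there is a future horoball $F$ with $F_0 \subset D^-$ and $F_0 \cap S \neq \emptyset$.
In particular, $\min\theta(S) \le 0$.
\end{lemma}

\begin{proof}
The nonempty closed set $J^-(D^+)_{-j}$ is not all of $\Sigma'_{-j}$.
In the first case this follows from finite speed, and in the second it misses the given horoball.
Let $y_j$ be a point of its boundary in $\Sigma'_{-j}$.
Then $J^+(y_j)$ meets $D^+$.
It does not meet $D^+ \setminus S$, for otherwise $I^+(y_j)$ would meet $D^+$, and so would $I^+(y)$ for all $y$ near $y_j$.
We apply Lemma~\ref{lm:limit} to $J^+(y_j)$, and then Lemma~\ref{lm:comp}.
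\end{proof}

\subsection{Walls}

A \emph{null line} is an achronal inextendible null geodesic.
The following is \cite[Theorem~IV.1]{Ga}, with the description of the hypersurface given in its proof.

\begin{theorem}[Null splitting theorem]\label{th:null}
Let $\eta$ be a null line in a null geodesically complete spacetime satisfying the null energy condition.
Then the components of $\del I^+(\eta)$ and $\del I^-(\eta)$ containing $\eta$ coincide, and form a smooth, closed, achronal, totally geodesic null hypersurface $H(\eta)$.
\end{theorem}

We call $H=H(\eta) \subset M'$ a \emph{wall}.
Its generators are null lines and identify $H$ with $\R \times H_0$.
The hypersurface $H_0 \subset \Sigma'$ is connected and marginal, where $\nu$ is chosen so that $\bn+\nu$ is tangent to $H$.
This $\nu$ points to the past side of $H$.
We call $H$ a \emph{compact wall} if $H_0$ is compact.

Suppose that $H_0$ separates $\Sigma'$.
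Then $H$ separates $M'$, since $\Sigma'$ is a deformation retract of $M'$.
Timelike curves cross $H$ in one direction only.
Hence the closed future side $F(H)$ is a connected future horoball, and the closed past side $P(H)$ is a connected past horoball.

We repeatedly use the following \emph{tangency principle}.
A connected totally geodesic submanifold which is tangent at one point to a closed totally geodesic hypersurface is contained in it.
Indeed, the set of points of tangency is closed, and the exponential map shows that it is open.
In particular, a wall is equal to $H(\eta)$ for each of its generators $\eta$.
Since null lines lift to null lines, the components of the preimage of a wall in a covering are walls.

\begin{lemma}\label{lm:wall}
Let $F$ be a future horoball and $P$ a past horoball.
\begin{enumerate}[{\rm (i)}]
\item If $\del F$ contains a null line $\eta$, then $H(\eta)$ is a component of $\del F$ and is open in $\del F$.
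Near $H(\eta)$, the set $F$ coincides with the closed future side of $H(\eta)$.
\item If $\Int F$ meets a wall, then it meets every generator of that wall.
\item If $I^+(F) \cap P=\emptyset$, then each point of $F \cap P$ lies on a wall which is a component of both $\del F$ and $\del P$.
This hypothesis holds if $F_0 \cap P_0$ has empty interior in $\Sigma'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $I^+(\eta) \subset F$ and $I^-(\eta) \cap F=\emptyset$, so $H(\eta) \subset \del F$.
It is closed, and it is open in $\del F$ by invariance of domain.
The last claim follows from $I^+(\del F) \subset F$ and $I^-(\del F) \cap F=\emptyset$.

(ii) The wall lies in the closure of $I^-(\eta)$ for each generator $\eta$.
Hence $\Int F$ meets $I^-(\eta)$, and therefore $\eta$.

(iii) The hypothesis implies $F \cap P \subset \del F \cap \del P$.
At $x \in F \cap P$, join a past inextendible causal curve in $F$ to a future inextendible one in $P$.
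The resulting curve lies in the achronal set $F \cap P$, so it is a null line, and (i) and its dual apply.
For the last claim, suppose that $p \ll q$ with $p \in F$ and $q \in P$.
Moving $p$ to the past in $F$ and $q$ to the future in $P$, we may assume $t(p)<0<t(q)$.
Then $I^+(p) \cap I^-(q) \cap \Sigma'$ is a nonempty open subset of $\Sigma'$ contained in $F_0 \cap P_0$.
\end{proof}

\subsection{Cyclic coverings}

Fix a primitive class $\alpha$.
Let $\pi:\hM=\R \times \hS \lra M$ be the associated infinite cyclic covering, with generating deck transformation $\tau$.
Choose a smooth function $z$ on $\hS$ with $z \circ \tau=z+1$, and extend it to $\hM$ independently of $t$.
Then $z$ is proper on $\hS$, and $\hS$ has the two ends $z \to \pm\infty$.
By finite speed, if $z$ is bounded above, or below, on one slice of a horoball, then the same holds on every slice.
Replacing $\alpha$ by $-\alpha$ replaces $(z,\tau)$ by $(-z,\tau^{-1})$.

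\begin{lemma}[Existence of compact walls]\label{lm:exist}
Let $F \subset \hM$ be a future horoball with $z$ bounded above on $F_0$.
Suppose that some slice $F_T$ is bounded or contains $\{z \le -R\}_T$ for some $R$.
Then $\del F$ contains a compact wall $H$ with the following property: if $H$ separates $\hM$, then $z$ is bounded above on $F(H)_0$.
\end{lemma}

\begin{proof}
The set $(\del F)_{T+1}$ is compact.
For $j>T+1$, let $W^j$ be the component of $\hS_j \setminus F$ containing the end $z \to +\infty$, and let $y_j$ be a point of its boundary in $\hS_j$.
Rays in $\del F$ ending at $y_j$ cross $(\del F)_{T+1}$, so they subconverge to a null line in $\del F$.
By Lemma~\ref{lm:wall}(i), its wall $H$ is compact and is an open component of $\del F$.
Hence $y_j \in H$ for some large $j$.
If $H$ separates, then $W^j$ meets $P(H) \setminus H$ near $y_j$, and so $W^j \subset P(H) \setminus H$.
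Thus $z$ is bounded above on $F(H)_j$.
\end{proof}

\begin{lemma}[Walls do not cross]\label{lm:nocross}
Let $H \neq H'$ be compact walls which separate $\hM$, with $z$ bounded above on $F(H)_0$ and $F(H')_0$.
Then $H \cap H'=\emptyset$, and $F(H)$, $F(H')$ are nested or disjoint.
\end{lemma}

\begin{proof}
Lemma~\ref{lm:exist} applies to $F(H) \cup F(H')$ and gives a wall in its boundary.
This wall has an open piece in common with $H$ or $H'$, say $H$, and is therefore equal to $H$.
Thus $H \subset P(H')$.
At a common point $H$ and $H'$ would be tangent, and hence equal.
So the connected set $F(H')$ misses $H$ and lies on one side of it.
\end{proof}

\section{A key step}\label{sc:key}

It is not clear a priori that any horoball satisfies the hypothesis of Lemma~\ref{lm:exist}.
To find a compact wall, we examine a minimal past horoball of $M$.
Minimal terminal sets were used for splitting problems by Garc\'ia-Heveling \cite{GH}.
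The barrier below is modeled on the perturbed test functions of periodic homogenization \cite{Ev}.

\begin{proposition}[Key step]\label{pr:key}
The covering $\hM$ contains a compact wall.
\end{proposition}

\begin{proof}
The argument has five steps.

\step{1}
Since $\Sigma$ is compact, the intersection of a decreasing sequence of past horoballs in $M$ is a past horoball, by Lemma~\ref{lm:limit}.
By second countability the same holds for any chain.
Zorn's lemma gives a minimal past horoball $P^* \subset M$.

Let $P \subset \pi^{-1}(P^*)$ be any past horoball of $\hM$.
The closure of $\pi(P)$ is a past horoball, as in the proof of Lemma~\ref{lm:limit}, and so equals $P^*$.
For $x \in \Int P^*$, the set $I^+(x)$ therefore meets $\pi(P)$.
This shows that
\begin{equation}\label{eq:onto}
\Int P^* \subset \pi(\Int P).
\end{equation}

Consider the sets $J^-(\pi^{-1}(P^*)_j \cap \{z \ge c_j\})$.
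We choose the integers $c_j$ so that the minimum of $z$ on their slices at $t=0$ lies in $[0,1)$.
A subsequential limit is a past horoball $P^+ \subset \pi^{-1}(P^*)$ with
\[ \tau P^+ \subset P^+, \qquad z \ge 0 \ \text{ on } P^+_0. \]
The same construction for $-\alpha$ gives a past horoball $P^- \subset \pi^{-1}(P^*)$ with $z \le 0$ on $P^-_0$.

Suppose that $\Int P^*$ contains a slice $\Sigma_T$.
By \eqref{eq:onto}, each $x \in \hS_T$ satisfies $\tau^i x \in \Int P^+$ for all large $i$.
The compactness of $\{0 \le z \le 1\}_T$ then gives $P^+_T \supset \{z \ge R\}_T$ for some $R$.
The dual of Lemma~\ref{lm:exist}, applied with $-z$, provides a compact wall.

Otherwise $\del P^*$ meets every slice.
Rays in $\del P^*$ starting on $\Sigma_{-j}$ then subconverge to a null line, and we get a wall $H \subset \del P^*$.
Put $Q:=H_0$.
If $\alpha|_Q=0$, then $H$ lifts to a compact wall of $\hM$.
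We assume from now on that $\alpha|_Q \neq 0$, and derive a contradiction.

\step{2}
We claim that $P^{\pm}$ do not meet $\pi^{-1}(H)$.
Suppose that $x \in P^+$ lies on a component $\widehat{H}$ of $\pi^{-1}(H)$.
A future inextendible causal curve in $P^+$ from $x$ stays in $\del\pi^{-1}(P^*)$, so it follows the generator of $\widehat{H}$.
The whole generator then lies in $\del P^+$, and $\widehat{H} \subset P^+$ by the dual of Lemma~\ref{lm:wall}(i).
But $\widehat{H}$ is invariant under a nontrivial power of $\tau$, which contradicts $z \ge 0$ on $P^+_0$.
The same argument applies to $P^-$.

Next, Lemma~\ref{lm:touch} gives $\min\theta(w) \le 0$ for every small positive function $w$ on $Q$.
If $Q$ separates $\Sigma$, we apply it with the future horoball $F(H)$.
If not, we apply it in the cyclic covering dual to $Q$, where both sides of the lifted graph are unbounded.
By Lemma~\ref{lm:collar}(i), $Q$ has a collar with
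\begin{equation}\label{eq:trapped}
\theta[\rho] \le 0 \qquad \text{for } \rho \ge 0.
\end{equation}
We may assume that its part $\{\rho>0\}$ lies in $\Int P^*$.

The collar lifts to $\widehat{Q} \times (-\delta_0,\delta_0)$, where $\widehat{Q}:=\pi^{-1}(Q)$.
There we replace $z(y,\rho)$ by $z(y):=z(y,0)$, which changes it by a bounded amount.
By \eqref{eq:onto} and the claim above, the following holds in the lifted collar:
\begin{equation}\label{eq:P}
\begin{gathered}
P^{\pm}_0 \text{ misses } \{\rho=0\} \text{ and meets every level with } \rho>0, \\
\text{and } \pm z \text{ is bounded below on } P^{\pm}_0.
\end{gathered}
\end{equation}

\step{3}
With the notation \eqref{eq:L}, we solve the cell problem
\begin{equation}\label{eq:cell}
\cL_\rho \zeta-\mu|\td\zeta|_\rho^2=\Lambda, \qquad \zeta=z+\chi,
\end{equation}
for a constant $\Lambda$ and a function $\chi$ on $Q$ of mean zero.
This is an equation on $Q$, since $\td z$ descends to $Q$.
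The map $(\chi,\Lambda) \longmapsto \cL_0\chi-\Lambda$, from mean zero $C^{2,1/2}$-functions and constants to $C^{0,1/2}(Q)$, has index zero.
It is injective by the maximum principle.
Hence \eqref{eq:cell} has a solution for $\rho=\mu=0$.
The implicit function theorem gives solutions $\zeta_{\rho,\mu}$ and $\Lambda(\rho,\mu)$ depending smoothly on $(\rho,\mu) \in [-r,r]^2$, for some $r \in (0,\delta_0)$.

Differentiating in $\mu$ at $(0,0)$, we get
\[ \cL_0(\del_\mu\chi)=|\td\zeta|_0^2+\del_\mu\Lambda. \]
If $\del_\mu\Lambda(0,0) \ge 0$, the strong maximum principle forces the right-hand side to vanish.
This is impossible, because $\td\zeta$ represents $\alpha|_Q \neq 0$.
After decreasing $r$, we thus have
\begin{equation}\label{eq:mono}
\del_\mu\Lambda \le -c<0 \qquad \text{on } [-r,r]^2.
\end{equation}

We are free to replace $\alpha$ by $-\alpha$.
This exchanges $P^+$ and $P^-$, and replaces $\zeta_{\rho,\mu}$ by $-\zeta_{\rho,-\mu}$ and $\Lambda(\rho,\mu)$ by $-\Lambda(\rho,-\mu)$.

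\step{4}
Let $0<\delta \le r$, and let $s:[0,\delta] \lra (0,\infty)$ be a smooth function with
\begin{equation}\label{eq:sbound}
|s'| \le r, \qquad |s''|+s|s'''| \le C_0.
\end{equation}
On $\widehat{Q} \times [0,\delta]$ we define
\begin{equation}\label{eq:f}
f(y,\rho):=\int_0^\rho \frac{\td\xi}{s(\xi)}+\zeta(y,\rho), \qquad
\zeta(y,\rho):=\zeta_{\rho,s'(\rho)}(y).
\end{equation}
We claim that there are $s_*,C_1>0$, depending on $C_0$ but not otherwise on $s$ or $\delta$, such that $s \le s_*$ implies $\del_\rho f>0$ and
\begin{equation}\label{eq:barrier}
\theta[f] \le s\big( \Lambda(\rho,s')+C_1 s \big).
\end{equation}

By \eqref{eq:sbound}, the quantities $D\zeta$, $D^2\zeta$, $\del_\rho\zeta$, $D\del_\rho\zeta$ and $s\,\del_\rho^2\zeta$ are bounded in terms of $C_0$, provided $s \le 1$.
For small $s$, the function $\sigma:=1/\del_\rho f=s/(1+s\,\del_\rho\zeta)$ is therefore positive and satisfies
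\[ \sigma=s+O(s^2), \qquad D\sigma=O(s^2), \qquad
 \del_\rho\sigma=\frac{s'-s^2\del_\rho^2\zeta}{(1+s\,\del_\rho\zeta)^2}=s'+O(s). \]
A level set of $f$ is locally a graph $\rho=w(y)$ with $D_iw=-\sigma D_i\zeta$.
Differentiating once more along the graph, we obtain
\[ D_iw=-sD_i\zeta+O(s^2), \qquad
 D_{ij}w=-s\big( D_{ij}\zeta-s'D_i\zeta D_j\zeta \big)+O(s^2). \]
Substitution in \eqref{eq:graph} gives
\[ \theta[f]=\theta[\rho]+s\big( \cL_\rho\zeta-s'|\td\zeta|_\rho^2 \big)+O(s^2), \]
where $\zeta$ is differentiated in $y$ only.
Now \eqref{eq:barrier} follows from \eqref{eq:trapped} and \eqref{eq:cell}.
We take $s_*$ and $C_1$ valid for both signs of $\alpha$.

\step{5}
For a suitable sign of $\alpha$ and some $\delta$, we construct positive functions $s_\ve$ on $[0,\delta]$, for all small $\ve>0$, with two properties:
\begin{enumerate}[(a)]
\item the associated functions $f_\ve$ in \eqref{eq:f} satisfy $\del_\rho f_\ve>0$ and $\theta[f_\ve]<0$;
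\item as $\ve \downarrow 0$, $s_\ve$ decreases to a smooth function which vanishes at some $\delta' \in (0,\delta]$.
\end{enumerate}

If $\Lambda(0,0) \neq 0$, we choose the sign so that $\Lambda(0,0)<0$.
By \eqref{eq:barrier}, we can take $s_\ve \equiv \ve$ and $\delta$ small.

Suppose that $\Lambda(0,0)=0$.
By \eqref{eq:mono}, there is a smooth function $m$ on a closed interval around $0$ with $m(0)=0$ and $\Lambda(\rho,m(\rho))=0$.
Changing the sign of $\alpha$ changes $m$ to $-m$.
We put $C_0:=2+2\max(|m'|+|m''|)$, take $s_* \le 1$ and $C_1$ from Step~4, and set $A:=2C_1/c$.
Define
\[ I(\rho):=\int_0^\rho \e^{-A\xi}m(\xi) \,\td\xi, \qquad
 s_\ve(\rho):=\e^{A\rho}\Big( I(\rho)-\min_{[0,\delta]}I+\ve \Big). \]
Then $s_\ve'=m+As_\ve$.
Both $s_\ve$ and $s_\ve'$ tend uniformly to $0$ as $\delta,\ve \to 0$.
We fix $\delta$ so small that, for both signs and all small $\ve$,
\[ s_\ve \le \min\{s_*,1/A\}, \qquad |s_\ve'| \le \min\{r,1/A\}. \]
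As $s_\ve''=m'+As_\ve'$ and $s_\ve'''=m''+As_\ve''$, the bounds \eqref{eq:sbound} hold.
By \eqref{eq:mono} we have $\Lambda(\rho,s_\ve') \le -cAs_\ve=-2C_1s_\ve$, so \eqref{eq:barrier} gives (a).
Finally we choose the sign of $\alpha$ so that $I(\delta) \le 0=I(0)$.
Then $I$ attains its minimum at some $\delta' \in (0,\delta]$, which gives (b).

Let $Z:=P^+_0 \cap (\widehat{Q} \times [0,\delta])$.
The function $z$ is proper and bounded below on $Z$, and $\zeta-z$ is bounded independently of $\ve$.
Hence $f_\ve$ attains its minimum on $Z$.
By \eqref{eq:P} we can fix $x_1 \in Z$ with $\rho(x_1)=\delta'/2$.
On $Z \cap \{\rho=\delta\}$ we have
\[ f_\ve-f_\ve(x_1) \ge \int_{\delta'/2}^{\delta}\frac{\td\xi}{s_\ve(\xi)}-C \]
with $C$ independent of $\ve$.
By (b), the right-hand side tends to $+\infty$ as $\ve \downarrow 0$.
Since $Z$ misses $\{\rho=0\}$, the minimum is attained in $\{0<\rho<\delta\}$ when $\ve$ is small.
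Lemma~\ref{lm:comp} gives $\theta[f_\ve] \ge 0$ at the minimum point, contrary to (a).
\end{proof}

\section{Foliations by walls}\label{sc:fol}

We call a compact wall $H \subset \hM$ \emph{positive} if it separates the two ends and $F(H)_0$ contains the end $z \to -\infty$.
We call it \emph{negative} if it is positive with respect to $-\alpha$.

\subsection{From one leaf to a foliation}

The following proposition is a version of \cite[Theorem~8]{GL2}.
We give a proof with horoballs, which yields the exact statement needed here in every dimension.

\begin{proposition}\label{pr:fol}
Suppose that a compact connected marginal hypersurface $Q$ separates the two ends of $\hS$, with $\nu$ pointing towards $z \to +\infty$.
Then there is a smooth submersion $U:\hM \lra \R$, with $U \circ \tau=U+1$ and $\del_tU<0$, whose level sets are the positive walls.
One of them has $Q$ as its slice at $t=0$.
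\end{proposition}

\begin{proof}
By Lemma~\ref{lm:touch}, its dual, and Lemma~\ref{lm:collar}(ii), $Q$ has a collar with $\theta[\rho] \equiv 0$.
Let $D^{\pm}$ be the sides of $Q$.
Lemma~\ref{lm:touch} and its dual also give a future horoball $F$ and a past horoball $P$, both meeting $Q$, with $F_0 \subset D^-$ and $P_0 \subset D^+$.

We first show that $Q \subset P$, by an exponential barrier as in \cite{Es,LMO}.
Otherwise there is a nonempty open set $V \subset Q$ whose closure misses $P$.
Since $Q$ is connected, it has a smooth function $\psi$ with all its critical points in $V$.
For large $A$, the function $w:=\e^{A\psi}$ satisfies $\cL_0w>0$ on $Q \setminus V$.
Put $f:=\rho-\ve w$, so that $\theta[f]=-\ve\cL_\rho w+O(\ve^2)$ by \eqref{eq:graph}.
The minimum of $f$ on $P_0 \cap \{|\rho| \le \delta_0/2\}$ is negative, so it is attained at a point $(y,\rho)$ with $0 \le \rho<\ve\max w$.
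For small $\ve$ we have $y \notin V$ and $\theta[f](y,\rho)<0$.
This contradicts Lemma~\ref{lm:comp}.

Hence $\emptyset \neq F_0 \cap P_0 \subset Q$.
By Lemma~\ref{lm:wall}(iii), $Q=H_0$ for a wall $H$, which is positive.
The same applies to every level set of the collar.
Thus the union $\Omega \subset \hS$ of the slices of all positive walls is nonempty and open.
By Lemma~\ref{lm:nocross}, distinct positive walls are disjoint and their future sides are nested.

To see that $\Omega$ is closed, let $H^j$ be positive walls with $H^j_0 \ni x_j \to x$.
For some $i$, all $H^j$ lie between $\tau^{-i}H$ and $\tau^iH$.
Pass to limits $F'$ of $F(H^j)$ and $P'$ of $P(H^j)$.
Then $I^+(F') \cap P'=\emptyset$ and $F'_0 \cup P'_0=\hS$.
Moreover $F'_0 \cap P'_0=\lim H^j_0$, which is compact and connected and contains $x$.
By Lemma~\ref{lm:wall}(iii), it is the slice of a wall.
This wall is positive, as $z$ is bounded above on $F'_0$ and below on $P'_0$.
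So $\Omega=\hS$.

We have foliated $\hS$ smoothly by compact connected leaves, each having a foliated product neighborhood.
The leaf space is a noncompact connected $1$-manifold, and $\tau$ moves every leaf in the direction of $\nu$.
So the leaves are the level sets of a submersion $U:\hS \lra \R$ with $U \circ \tau=U+1$ and $\td U(\nu)>0$.

Let $\Phi(t,x)$ be the point at time $t$ on the generator through $x \in \hS$.
The map $\Phi$ is smooth and injective, and it sends $\R \times H'_0$ diffeomorphically to $H'$ for each positive wall $H'$.
A Jacobi field of a variation through null geodesics has constant inner product with the tangent vector.
Hence a variation of generators which is transverse to the wall at $t=0$ stays transverse, and $\Phi$ is a local diffeomorphism.
By finite speed $\Phi$ is proper, so it is a diffeomorphism onto $\hM$.
We extend $U$ to be constant on the walls.
Then $\del_tU<0$, since the future side of $\{U=u\}$ is $\{U \le u\}$.
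\end{proof}

\subsection{Existence of the foliations}

\begin{theorem}[Null foliations]\label{th:fol}
For every primitive class $\alpha$, the covering $\hM$ contains a positive wall.
Hence the conclusion of Proposition~$\ref{pr:fol}$ holds, and $U$ descends to a submersion $U_\alpha:M \lra \R/\Z$ representing $\alpha$.
\end{theorem}

\begin{proof}
We improve the wall of Proposition~\ref{pr:key} in three steps.

\step{1}
\emph{Every compact wall $H$ separates $\hM$.}
Otherwise some loop $\gamma$ in $\hS$ crosses $Q=H_0$ exactly once.
For large $d$, $Q$ embeds in the compact manifold $\Sigma':=\hS/\langle\tau^d\rangle$, and the image of $\gamma$ crosses it exactly once.
The class $\beta \in H^1(\Sigma';\Z)$ dual to $Q$ thus has $\beta(\gamma)=\pm 1$.
A lift of $Q$ separates the ends of the covering associated with $\beta$.
By Proposition~\ref{pr:fol}, applied to $\R \times \Sigma'$, $Q$ is a fiber of a fibration of $\Sigma'$ over the circle in the class $\pm\beta$.
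So a class which vanishes on $Q$ is a multiple of $\beta$.
The pull-back of $\alpha$ to $\Sigma'$ is nonzero and vanishes on both $Q$ and $\gamma$, a contradiction.

\step{2}
\emph{Some compact wall separates the two ends.}
Take a compact wall $H$ from Proposition~\ref{pr:key}.
We may assume that one side of $H_0$ is bounded and, after reversing time if necessary, that this side is $F(H)_0$.

Fix a large $R$.
In $\hS_{-j}$, follow a path $c_j$ from a point of $F(H)$ up to its first point in $J^-(\{|z| \ge R\}_0)$.
The set $J^+(c_j)_0$ is connected and meets both $F(H)_0$ and $\{|z|=R\}$.
It lies in $\{|z| \le R\}$, as in the proof of Lemma~\ref{lm:touch}.
In the limit we get a future horoball $F$ whose slice $F_0$ has the same properties.
By Lemma~\ref{lm:exist} and Step~1, $\del F$ contains a compact separating wall $H'$ with $z$ bounded above on $F(H')_0$.
It suffices to show that $F(H')_0$ is unbounded.

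Suppose that it is bounded.
Then $F(H')$ and $\tau^iF(H')$ cannot be nested for $i \neq 0$, so they are disjoint by Lemma~\ref{lm:nocross}.
By Lemma~\ref{lm:wall}(i), $F_0 \cap F(H')$ is open and closed in $F_0$, and hence $F_0 \subset F(H')$.
Choose, independently of $R$, finitely many bounded open sets $V_l \subset \hS$ whose translates cover $\hS$, together with points $q_l$ such that $V_l \subset I^-(q_l)$.
If $R$ is large, the connected set $F_0$ meets two different translates of one $V_l$.
Then $F(H')$ contains two different translates of $q_l$, which contradicts the disjointness.

\step{3}
We now have a positive or a negative wall.
By symmetry it remains to show that \emph{if there is a positive wall, then there is a negative one}.
Let $U$ be as in Proposition~\ref{pr:fol}, and note that $U-z$ is bounded on each slice.
Consider the sets $J^+(\{U \ge c_j\}_{-j})$, with integers $c_j$ chosen so that the minimum of $U$ on their slices at $t=0$ lies in $[0,1)$.
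These slices are connected and $U$ is unbounded on them.
A subsequential limit is therefore a future horoball $F$ such that $\tau F \subset F$, $U \ge 0$ on $F_0$, and $F_0$ meets $\{U=u\}$ for every $u \ge 1$.

Since $\del_tU<0$, each wall $\{U=u\}$ with $u \ge 1$ meets $\Int F$.
By Lemma~\ref{lm:wall}(ii), all generators of these walls enter $\Int F$.
By compactness, $F$ contains $\{1 \le U \le 2\}_T$ for some $T$, and hence it contains $\{U \ge 1\}_T$.
Lemma~\ref{lm:exist} for $-z$ and Step~1 give a compact separating wall $H'$ with $z$ bounded below on $F(H')_0$.

If $F(H')_0$ were bounded, then at a maximum point of $U$ on it the normal $\nu$ of $H'_0$ would agree with that of the level set of $U$.
The tangency principle would make $H'$ a positive wall, whose future side is unbounded.
So $F(H')_0$ is unbounded, and $H'$ is negative.
\end{proof}

\section{Proof of the splitting theorem}\label{sc:split}

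For a primitive class $\alpha$, let $\ell_\alpha:=\nabla U_\alpha$.
This null vector field generates the fibers of $U_\alpha$.
Since they are totally geodesic, for $X \perp \ell_\alpha$ we have
\begin{equation}\label{eq:tg}
\nabla_X\ell_\alpha \in \R\ell_\alpha, \qquad
g\big( R(X,\ell_\alpha)\ell_\alpha,X \big)=0, \qquad
\Ric(\ell_\alpha,X)=0.
\end{equation}
The second identity is the Riccati equation, and its trace is $\Ric(\ell_\alpha,\ell_\alpha)=0$.
So $\ell_\alpha$ minimizes $\Ric(v,v)$ on the null cone, which gives the third.

\subsection{Intersections of the foliations}

\begin{lemma}[Cross-sections]\label{lm:section}
If a positive wall $H$ and a negative wall $H'$ meet, then they are transverse, and $H \cap H'$ meets each generator of $H$ exactly once and transversally.
Thus $H \cap H'$ is a compact, connected, totally geodesic spacelike submanifold, isotopic to $H_0$ in $H$.
\end{lemma}

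\begin{proof}
The walls are distinct, so they are transverse by the tangency principle.
In particular, no generator of $H$ is tangent to $H'$, and $H$ meets the interiors of $F(H')$ and $P(H')$.
By Lemma~\ref{lm:wall}(ii) and its dual, so does every generator of $H$.
Each generator therefore crosses $H'$, and it can do so only from the past side to the future side.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th:main}${\rm (i)}]
The first assertion is Theorem~\ref{th:fol}.
For the second, lift $(U_\alpha,U_{-\alpha})$ to a submersion $\Psi:\hM \lra \R^2$.
Its image is open, is invariant under $(u,v) \longmapsto (u+1,v-1)$, and meets each line $\{u\} \times \R$ in a nonempty interval.
By a partition of unity, the image contains the graph of a smooth function $v$ with $v(u+1)=v(u)-1$.
Let $W$ be the preimage of this graph.
By Lemma~\ref{lm:section}, $W$ is a $\tau$-invariant hypersurface which meets each generator of each positive wall once and transversally.
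Hence $W/\langle\tau\rangle$ is diffeomorphic to $\Sigma$.

The fibers of $U_\alpha$ in $W/\langle\tau\rangle$ are spacelike and totally geodesic.
Let $X$ be the vector field on $W/\langle\tau\rangle$ orthogonal to them with $\td U_\alpha(X)=1$.
Its flow maps fibers to fibers, and it does so isometrically because their second fundamental forms vanish.
Thus $\Sigma$ is the mapping torus of an isometry of a compact Riemannian manifold $Q$.
The isometry group of $Q$ is a compact Lie group, so a power of this isometry is isotopic to the identity.
The corresponding finite cover of $\Sigma$ is $Q \times S^1$.
\end{proof}

For $x \in M$ and a subspace $\Pi \subset H^1(M;\Q)$, let $E_\Pi(x) \subset T_xM$ be the span of the vectors $\ell_\alpha(x)$ with $\alpha \in \Pi$ primitive.

\begin{lemma}[Dimension count]\label{lm:dim}
Let $\alpha_1,\ldots,\alpha_j$, $j \ge 1$, be primitive classes forming a basis of $\Pi$.
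Then $\ell_{-\alpha_1},\ell_{\alpha_1},\ldots,\ell_{\alpha_j}$ form a basis of $E_\Pi(x)$, and $E_\Pi(x)$ is the normal space of a compact totally geodesic spacelike submanifold through $x$.
In particular, $k \le n$.
\end{lemma}

\begin{proof}
We construct compact, connected, totally geodesic spacelike submanifolds $S^{(1)} \supset \cdots \supset S^{(j)}$ through $x$ with the following properties.
The normal space of $S^{(i)}$ at $x$ has the basis $\ell_{-\alpha_1},\ell_{\alpha_1},\ldots,\ell_{\alpha_i}$.
The kernel of the restriction $H^1(M;\Q) \lra H^1(S^{(i)};\Q)$ is spanned by $\alpha_1,\ldots,\alpha_i$.
Recall that, for a fibration of a compact connected manifold over the circle, the classes vanishing on a component of a fiber are the multiples of the class of the fibration.

For $S^{(1)}$ we take the projection to $M$ of the cross-section in Lemma~\ref{lm:section}, with $\alpha=\alpha_1$.
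It is isotopic to a fiber of $U_{\alpha_1}|_\Sigma$, so it has the required properties.

Suppose that $S^{(i)}$ is given and $\beta$ is primitive.
By the tangency principle, the restriction of $U_\beta$ to $S^{(i)}$ is either constant or a submersion.
For $\beta=\alpha_{i+1}$ it is not constant, since $\alpha_{i+1}$ does not vanish on $S^{(i)}$.
It is thus a fibration over the circle, and we let $S^{(i+1)}$ be the component through $x$ of its fiber.

Finally, let $\beta \in \Pi$ be primitive.
It vanishes on $S^{(j)}$, so the restriction of $U_\beta$ lifts to a real function and has a critical point.
It is therefore constant, and $\ell_\beta(x)$ is normal to $S^{(j)}$.
\end{proof}

\begin{lemma}[Density]\label{lm:dense}
Let $\Pi \neq 0$.
A homogeneous polynomial on $E_\Pi(x)$ which vanishes at $\ell_\alpha(x)$ for all primitive $\alpha \in \Pi$ vanishes on all null vectors of $E_\Pi(x)$.
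\end{lemma}

\begin{proof}
We use induction on $j=\dim\Pi$.
For $j=1$, the only null directions are those of $\ell_{\pm\alpha}$.
For $j \ge 2$, Lemma~\ref{lm:dim} shows that distinct hyperplanes $\Pi' \subset \Pi$ give distinct Lorentzian hyperplanes $E_{\Pi'}(x) \subset E_\Pi(x)$.
By induction, the polynomial vanishes on infinitely many round hyperspheres in the $(j-1)$-sphere of null directions (pairs of points if $j=2$).
After stereographic projection we get a polynomial on $\R^{j-1}$ which vanishes on infinitely many spheres or hyperplanes.
Such a polynomial is zero.
\end{proof}

\subsection{Global splitting}

The idea that many totally geodesic null hypersurfaces force a warped product structure goes back to Zeghib \cite{Ze}.
In our situation Lemma~\ref{lm:dense} allows a short direct argument.

\begin{proof}[Proof of Theorem~$\ref{th:main}${\rm (ii), (iii)}]
Let $k \ge 2$ and $E:=E_{H^1(M;\Q)}$.
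By Lemma~\ref{lm:dim}, $E$ is a smooth Lorentzian distribution of rank $k+1 \ge 3$.
Its complement $E^\perp=\bigcap_\alpha \ker \td U_\alpha$ is integrable, with compact totally geodesic leaves.

For $Z \in E^\perp$, define an endomorphism $A_Z$ of $E$ by
\[ g(A_ZX',X)=g(Z,\nabla_XX') \]
for sections $X,X'$ of $E$.
By \eqref{eq:tg}, $A_Z\ell_\alpha$ is orthogonal to $E \cap \ell_\alpha^\perp$, that is, $A_Z\ell_\alpha \wedge \ell_\alpha=0$.
By Lemma~\ref{lm:dense}, every null vector of $E$ is an eigenvector of $A_Z$.
As the rank of $E$ is at least $3$, $A_Z$ is a multiple of the identity.
Hence $E$ is integrable, with totally umbilic leaves.

We apply \cite[Theorem~1]{PR}.
It states that a simply connected pseudo-Riemannian manifold with two complementary orthogonal foliations, one totally geodesic with complete leaves and the other totally umbilic, is their twisted product.
The universal cover of $M$ is thus $(Y \times B,h+N^2g_B)$, where $(Y,h)$ is complete and Riemannian, $B$ is tangent to $E$, and $N$ is a positive function on $Y \times B$.
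For vector fields $Z$ on $Y$ and $X$ on $B$, we have $\Ric(Z,X)=-k\,ZX(\log N)$ (see \cite{FGKU}).
This vanishes by \eqref{eq:tg}, since the $\ell_\alpha$ span $E$.
So $N$ is the product of a function on $Y$ and a function on $B$, and we absorb the latter into $g_B$.

The lifts of the functions $U_\alpha$ are constant along $Y$.
Each of them foliates $B$ by closed totally geodesic null hypersurfaces.
Hence the curvature of $B$ satisfies $g_B(R^B(X,\ell)\ell,X)=0$ for $\ell=\ell_\alpha$ and $X \perp \ell$.
Substitute $X=g_B(e,\ell)e'-g_B(e',\ell)e$ with fixed vectors $e,e'$.
Lemma~\ref{lm:dense} then gives the same identity for all null $\ell$ and all $X \perp \ell$.
Since $\dim B \ge 3$, this vanishing on degenerate planes implies that $B$ has constant curvature, by \cite[Proposition~8.28]{ON} and Schur's lemma.

Null geodesics of $B$ are null geodesics of the warped product, so $B$ is null complete.
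A null complete locally symmetric Lorentzian manifold is complete \cite{La}.
Therefore $B$ is Minkowski space, de Sitter space, or the universal cover of anti-de Sitter space.
The last is excluded because $t$ restricts to a Cauchy time function on $\{y\} \times B$.
In de Sitter space, viewed as a quadric in $\R^{1,k+1}$, the closed connected totally geodesic null hypersurfaces are the sections by linear null hyperplanes.
Any two of these meet, so they cannot form a foliation.
Thus $B=\R^{1,k}$, which proves (ii).

If $k=n$, then $M=\R^{1,n}/\Gamma$.
Each $U_\alpha$ lifts to a $\Gamma$-invariant foliation by null hyperplanes, which are necessarily parallel.
The linear part of any element of $\Gamma$ thus preserves the direction of every $\ell_\alpha$.
By Lemma~\ref{lm:dense} it is a multiple of the identity, and so it is the identity, as it preserves the metric and the time orientation.
Hence $\Gamma$ is a discrete group of translations of rank $b_1=n$, that is, a lattice in a hyperplane $V$.
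A causal line in $V$ would project to an inextendible causal curve inside the compact set $V/\Gamma$, which global hyperbolicity forbids.
So $V$ is spacelike, and (iii) follows.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cr:main}$]
Suppose that $(M,g)$ is null geodesically complete and $\dim\Sigma=3$.
If $\pi_1(\Sigma)$ is finite, then $\Sigma$ is covered by $S^3$, by Perelman's theorem.
Otherwise we use the fact that a closed $3$-manifold with infinite fundamental group has a finite cover with $b_1>0$.
This is a consequence of geometrization and Agol's theorem \cite{Ag} (see \cite{AFW}), and it is used for the same purpose in \cite{GL3}.
By Theorem~\ref{th:main}(i), a finite cover of $\Sigma$ is $Q \times S^1$, with $Q$ an orientable surface of genus $\gamma$.
Part (ii) gives $2\gamma+1 \le 3$.
If $\gamma=0$, then (2) holds.
If $\gamma=1$, then (iii) applies to this cover.
If $\dim\Sigma=2$ and $\Sigma$ is not covered by $S^2$, then an orientable cover has $b_1 \ge 2$, and (ii) and (iii) apply directly.

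It remains to treat the case in which $M=\R^{1,n}/\Gamma$ and a subgroup $\Gamma_0 \subset \Gamma$ of finite index is a lattice in a spacelike hyperplane $V$.
We may take $\Gamma_0$ normal.
The linear parts of $\Gamma$ then preserve $V$ and its future unit normal.
So $\Gamma$ acts on the associated time coordinate by translations.
This action factors through the finite group $\Gamma/\Gamma_0$ and is therefore trivial, which gives (3).
\end{proof}

Three comments on the scope of these results follow.

\begin{remark}[Sharpness]\label{rm:sharp}
The Nariai spacetime $dS_2 \times S^2$ is complete and Einstein with $k=1$, and its universal cover is not of the form in Theorem~\ref{th:main}(ii).
To see that $N$ need not be constant, let $Y$ be a round sphere of dimension at least $2$.
For a null vector $v$ of $h+N^2g_0$ with component $Z$ along $Y$,
\[ \Ric(v,v)=\Ric_h(Z,Z)-(k+1)\frac{\nabla^2N(Z,Z)}{N}
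 +\bigg( \frac{\Delta N}{N}+k\frac{|\nabla N|^2}{N^2} \bigg)|Z|^2. \]
This is nonnegative for every $N$ which is $C^2$-close to $1$.
The quotient by a spacelike lattice of rank $k$ has the Cauchy hypersurface $Y \times T^k$.
It is null complete, being conformal to a complete product by a factor bounded away from $0$ and $\infty$.
\end{remark}

\begin{remark}[One-sided completeness]
By \cite{Mu}, every spatially compact globally hyperbolic conformal class of dimension at least $3$ contains a future causally complete metric satisfying the null energy condition.
Consequently, unlike in Theorem~\ref{th:GL}, the topology cannot decide in which time direction the incompleteness in Corollary~\ref{cr:main} occurs.
\end{remark}

\begin{remark}[Higher dimensions]
For $n \ge 4$, Theorem~\ref{th:main} gives no information if $\pi_1(\Sigma)$ is infinite and all finite covers of $\Sigma$ have $b_1=0$.
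We do not know whether the hypotheses force $\pi_1(\Sigma)$ to be virtually abelian in every dimension, as they do for $n \le 3$.
\end{remark}

\end{document}
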